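\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{MainThm}{Theorem}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Facts}[Thm]{Facts}
\numberwithin{equation}{section}

\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\cf}{cf}
\newcommand{\pow}{\mathcal P}
\newcommand{\forc}{\Vdash}
\newcommand{\rest}{{\restriction}}
\newcommand{\conc}{{}^\frown}
\newcommand{\up}[1]{\lceil #1\rceil_a}

\begin{document}

\title{Nested products, near coherence and large continuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Near coherence of filters (NCF) says that any two nonprincipal ultrafilters on $\omega$ have the same image under some finite-to-one function.

We show that NCF is consistent with arbitrarily large continuum. Starting from CH, we force NCF together with $\mathfrak u=\aleph_1$, $\mathfrak d=\delta$ and $\mathfrak c=\mu$, for any regular $\delta\geq\aleph_2$ and any $\mu=\mu^{\aleph_0}\geq\delta$.

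The forcing resembles a countable support product of Miller forcings, but its factors are coupled: a factor may move only if all factors of smaller index move as well. We prove fusion and rapid reading for this product, and deduce that it preserves P-points.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{BS87}, Blass and Shelah construct a model of \emph{near coherence of filters}, a principle isolated in \cite{Bl86}. We recall its definition.

By an ultrafilter we mean a nonprincipal ultrafilter on $\omega$. The image of an ultrafilter $U$ under $\pi:\omega\to\omega$ is $\pi(U)=\{X\subseteq\omega:\pi^{-1}[X]\in U\}$. Two ultrafilters are \emph{nearly coherent} if they have the same image under some finite-to-one function. NCF states that any two ultrafilters are nearly coherent.

NCF has equivalents in other fields \cite{Bl87}: the Stone--\v Cech remainder of the half-line has only one composant, and the ideal of compact operators on Hilbert space is not the sum of two smaller ideals. It implies that there are no Q-points and that $\mathfrak u<\mathfrak d$ \cite{Bl86}. Here $\mathfrak u$ is the least size of a base of an ultrafilter, and $\mathfrak d$ is the least size of a dominating family; see \cite{Bl10} for these and the other cardinal characteristics mentioned below.

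The simplest known model comes from \cite{BS89}:
\begin{quote}
Under CH, the countable support iteration of Miller forcing of length $\omega_2$ forces NCF, $\mathfrak u=\aleph_1$ and $\mathfrak d=\mathfrak c=\aleph_2$.
\end{quote}
Further models appear in \cite{Bl89,MS09}. As far as we know, all previous models of NCF have these same values. Some of its consequences have been obtained with larger continuum: $\mathfrak u<\mathfrak d$ can hold with arbitrary uncountable regular values \cite{BS89b}, and all ultrapowers of $\omega$ can have cofinality above $\mathfrak b^+$ \cite{MS11}.

We prove that NCF itself puts no bound on the continuum:

\begin{MainThm}\label{thm:main}
Assume CH. Let $\delta\geq\aleph_2$ be regular and let $\mu=\mu^{\aleph_0}\geq\delta$. Then there is a proper, $\aleph_2$-cc forcing $P$ which preserves all P-points and forces
\[
 \mathrm{NCF},\qquad \mathfrak u=\aleph_1,\qquad \mathfrak d=\delta,\qquad \mathfrak c=\mu .
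\]
\end{MainThm}

In particular, NCF does not imply $\mathfrak d=\mathfrak c$. The restrictions on $\delta$ are necessary. If $U$ has a base of size less than $\mathfrak d$, then $\mathfrak d$ is the cofinality of the linear order $\omega^\omega/U$, and so $\mathfrak d$ is regular. Thus, over a model of GCH, the theorem realizes every pair of values for $\mathfrak d$ and $\mathfrak c$ that is compatible with NCF and $\mathfrak u=\aleph_1$.

The finite-to-one functions can be chosen in advance:

\begin{MainThm}\label{thm:uniform}
In the extension by $P$ there are finite-to-one functions $(\pi_i)_{i<\delta}$ such that any two ultrafilters have the same image under $\pi_i$ for all sufficiently large $i$.
\end{MainThm}

The usual routes to NCF do not lead to Theorem~\ref{thm:main}. Countable support iterations give $\mathfrak c\leq\aleph_2$. A finite support iteration of nontrivial ccc forcings adds Cohen reals, and these destroy the ultrafilters of the ground model. The principle $\mathfrak u<\mathfrak g$, from which NCF is often derived, implies $\mathfrak b=\mathfrak u$ and $\mathfrak g=\mathfrak c$ \cite{Bl90}. Since $\mathfrak g\leq\mathfrak b^+$ \cite{Sh08}, it implies $\mathfrak c=\mathfrak u^+$.

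We follow instead the approach to large continuum of Kellner and Shelah \cite{KS09}. They alter the countable support product so that fusion and rapid reading remain provable, while a $\Delta$-system argument still gives the $\aleph_2$-cc. Their forcing and its descendants \cite{KS12,FGKS,CKM} are $\omega^\omega$-bounding, so over CH they keep $\mathfrak d=\aleph_1$, and NCF fails. Our factors add unbounded reals. They are modelled on the forcings of Miller \cite{Mi84} and Matet (see \cite{Bl89}). The new ingredient is the way in which they are coupled.

Our method keeps $\mathfrak u=\aleph_1$. It leaves open whether NCF is consistent with $\mathfrak u>\aleph_1$, and whether $\mathfrak u<\mathfrak g$ is consistent with $\mathfrak c>\aleph_2$.

The proofs use only the basic theory of proper forcing and the existence of idempotent ultrafilters. Smaller conditions are stronger. For $y\subseteq\omega$ we set $k+y=\{k+n:n\in y\}$ and $y-k=\{n:k+n\in y\}$. We identify $\pow(\omega)$ with the Cantor space.

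\subsection*{Annotated contents}
The first part develops the forcing. It needs CH only for the chain condition.
\begin{description}
\item[Section~\ref{sec:patterns}] Patterns describe which factors move at which time. Substitutions translate one family of patterns into another.
\item[Section~\ref{sec:product}] We define the nested product $P$ and prove the $\aleph_2$-cc.
\item[Section~\ref{sec:fusion}] We prove fusion and conclude that $P$ is proper.
\item[Section~\ref{sec:records}] A Ramsey argument shows that a name can be made to see only the records of the future. Staircases make these records predictable. This gives rapid reading.
\item[Section~\ref{sec:ppoints}] Rapid reading and the same Ramsey argument show that $P$ preserves P-points.
\end{description}
The second part proves Theorems~\ref{thm:main} and~\ref{thm:uniform}.
\begin{description}
\item[Section~\ref{sec:ncf}] Any unbounded set of indices contains two whose generic reals are far apart. This implies NCF.
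\item[Section~\ref{sec:values}] We compute $\mathfrak d$ and $\mathfrak c$.
\end{description}

\section{patterns and substitutions}\label{sec:patterns}

Fix an infinite ordinal $\Lambda$, the index set of the product. We call its elements \emph{rows}, and we write $\infty$ for $\Lambda$ itself.

\begin{Def}
\begin{itemize}
\item A \emph{frame} is a sequence $L=(L_n)_{n\in\omega}$ of finite subsets of $\Lambda$ with $0\in L_0\subseteq L_1\subseteq\cdots$. Its domain is $\dom(L)=\bigcup_nL_n$.
\item Let $t$ be a sequence with values in $\dom(L)\cup\{\infty\}$. The entry $t(m)$ \emph{releases} those elements of $L_{m+1}$ that are smaller than $t(m)$. For finite $t$, the set $K_L(t)$ consists of $\infty$, the elements of $L_0$, and everything released by an entry of $t$.
\item An \emph{$L$-pattern} is an infinite sequence $z$ with $z(n)\in K_L(z\rest n)$ for all $n$. A \emph{stem} is a finite initial segment of a pattern. A \emph{word} is a pattern that is eventually $0$.
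\item For a pattern or stem $z$ and $\alpha\in\dom(L)$, set $z_\alpha=\{n:\alpha<z(n)\}$.
\end{itemize}
\end{Def}

The idea is that at time $n$ the rows below $z(n)$ move and the other rows rest. So $z_\alpha$ is the set of times at which row $\alpha$ moves. These sets decrease as $\alpha$ increases, and together they determine $z$.

The values $0$ and $\infty$ are always available. Since $K_L(t)\subseteq L_{|t|}\cup\{\infty\}$, there are only finitely many stems of each length.

We call $\eta>0$ a \emph{record} of $z$ from $n$ on if $\eta=z(j)$ for some $j\geq n$ such that $z(i)<\eta$ whenever $n\leq i<j$. Let $\rec_n(z)$ be the set of these records. An entry releases only values smaller than itself, so every pattern satisfies
\begin{equation}\label{eq:rec}
 \rec_n(z)\subseteq K_L(z\rest n).
\end{equation}

\begin{Def}
Let $L,L'$ be frames with $\dom(L)\subseteq\dom(L')$. A \emph{substitution} $\theta:L'\to L$ consists of maps $\theta_\alpha:\pow(\omega)\to\pow(\omega)$ for $\alpha\in\dom(L)$, and of natural numbers $m_0\leq c_0<m_1\leq c_1<\cdots$, such that for all $\alpha$, $y$ and $n$:
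\begin{itemize}
\item[(S1)] $\theta_\alpha(y)\cap m_n$ depends only on $\alpha$ and $y\cap n$.
\item[(S2)] If $n\in y$, then $c_n\in\theta_\alpha(y)$. If $n\notin y$, then $\theta_\alpha(y)\cap[m_n,m_{n+1})=\emptyset$.
\item[(S3)] For every $L'$-pattern $z$ there is an $L$-pattern $\theta(z)$ such that $\theta(z)_\alpha=\theta_\alpha(z_\alpha)$ for all $\alpha\in\dom(L)$.
\end{itemize}
\end{Def}

Note that $m_n\geq n$, that $\theta$ maps words to words, and that
\begin{equation}\label{eq:full}
 \theta(z)(c_n)=\infty\quad\text{whenever $z(n)$ is above all elements of $\dom(L)$.}
\end{equation}
By (S1), the stem $\theta(z)\rest m_n$ depends only on $t=z\rest n$. We denote it by $\theta(t)$.

If $\theta':L''\to L'$ is a substitution with parameters $m'_n,c'_n$, then the maps $\theta_\alpha\circ\theta'_\alpha$ form a substitution $\theta\circ\theta':L''\to L$, with parameters $m_{m'_n}$ and $c_{c'_n}$.

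Most substitutions that we need simply replace each time by a fixed block. For $a\subseteq\Lambda$ and $\eta\leq\infty$, let $\up\eta$ be the least element of $a\cup\{\infty\}$ that is $\geq\eta$.

\begin{Lem}\label{lem:blocks}
Let $L$ be a frame with domain $a$, let $m_0\leq c_0<m_1\leq\cdots$, and let $s$ be an $L$-stem of length $m_0$. For each $n$ let $v_n:[m_n,m_{n+1})\to a\cup\{\infty\}$ be such that $v_n(c_n)=\infty$ and each entry of $v_n$ belongs to $K_L(s)$ or is released by an earlier entry of $v_n$. Set
\[
 \theta_\alpha(y)=s_\alpha\cup\bigcup_{n\in y}\{j\in[m_n,m_{n+1}):\alpha<v_n(j)\}\qquad(\alpha\in a).
\]
Then $\theta:L'\to L$ is a substitution for every frame $L'$ with $a\subseteq\dom(L')$ that satisfies
\begin{equation}\label{eq:slow}
 \up\eta\in K_L(s)\ \text{ for }\eta\in L'_0,\qquad
 \up\eta\in L_{c_n+1}\cup\{\infty\}\ \text{ for }\eta\in L'_{n+1}.
\end{equation}
The frame $L'=L$ satisfies \eqref{eq:slow}. Given finitely many such systems and a countable set $b\subseteq\Lambda$ containing their domains, there is a single frame with domain $b$ that satisfies \eqref{eq:slow} for all of them.
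\end{Lem}

\begin{proof}
(S1) and (S2) are immediate. Given an $L'$-pattern $z$, let $u$ start with $s$ and have the value $\min(v_n(j),\up{z(n)})$ at $j\in[m_n,m_{n+1})$. Then $u_\alpha=\theta_\alpha(z_\alpha)$ for $\alpha\in a$. We show by induction on $n$ that $u\rest m_n$ is an $L$-stem and that $\up\eta\in K_L(u\rest m_n)$ for all $\eta\in K_{L'}(z\rest n)$. For $n=0$ this is assumed.

Suppose it holds for $n$, and set $\xi=\up{z(n)}$. So $\xi\in K_L(u\rest m_n)$. An entry of $u$ in $[m_n,m_{n+1})$ is either $\xi$ or an entry $\eta<\xi$ of $v_n$. In the second case, $\eta$ belongs to $K_L(s)$ or is released by an earlier entry of $v_n$, and that entry still releases $\eta$ after it is cut down to $\xi$. Hence $u\rest m_{n+1}$ is a stem. Now let $\eta$ be released by $z(n)$. Then $\up\eta\leq\xi$. If $\up\eta=\xi$, we are done. Otherwise $\up\eta\in L_{c_n+1}$, and it is released by $u(c_n)=\xi$.

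The frame $L$ satisfies \eqref{eq:slow} because $c_n\geq n$. For the last claim, enumerate $b$ starting with $0$. Let $L'_0=\{0\}$, and let $L'_{n+1}$ consist of those among the first $n+1$ elements of $b$ that meet the second requirement of \eqref{eq:slow} for each of the systems.
\end{proof}

One instance is \emph{thinning} to an infinite set $C=\{c_0<c_1<\cdots\}$. Here $m_n=c_n$, $v_n(c_n)=\infty$, and all other entries of $s$ and $v_n$ are $0$. For $C=\omega$, each $\theta_\alpha$ is the identity.

\section{A nested variant of the countable support product}\label{sec:product}

A \emph{coding} is a continuous map $\phi:\pow(\omega)\to\pow(\omega)$ such that $\phi(y)$ is finite if and only if $y$ is finite. Codings are closed under composition. By (S1) and (S2), each map $\theta_\alpha$ of a substitution is a coding.

\begin{Def}
A condition $p\in P$ consists of a frame $L^p$ and of a coding $\phi^p_\alpha$ for each $\alpha$ in $\dom(p):=\dom(L^p)$. We set $q\leq p$ if there is a substitution $\theta:L^q\to L^p$ such that
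\[
 \phi^q_\alpha=\phi^p_\alpha\circ\theta_\alpha\quad\text{for all }\alpha\in\dom(p).
\]
\end{Def}

This is a preorder, and $|P|=|\Lambda|^{\aleph_0}$. The condition $p$ says that for some pattern $z$, the generic real at each $\alpha\in\dom(p)$ is $\phi^p_\alpha(z_\alpha)$. We speak of patterns, stems and words of $p$, meaning those of $L^p$. If $\theta:L'\to L^p$ and $\dom(L')=\dom(p)$, then $p\circ\theta$ is the condition with frame $L'$ and codings $\phi^p_\alpha\circ\theta_\alpha$.

For a stem $t$ of $p$ of length $k$, let $p\wedge t$ be the condition with frame
\[
 \bigl(K_{L^p}(t)\setminus\{\infty\},\ L^p_{k+1},\ L^p_{k+2},\ \dots\bigr)
\]
and codings $y\mapsto\phi^p_\alpha(t_\alpha\cup(k+y))$. Its patterns are exactly those $z$ for which $t\conc z$ is a pattern of $p$. So $p\wedge t\leq p$ and $(p\wedge t)\wedge t'=p\wedge(t\conc t')$.

\begin{Facts}\label{facts}
\begin{enumerate}
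\item If $\theta$ witnesses $q\leq p$, $t$ is a stem of $q$, and $t'$ is an initial segment of $\theta(t)$, then $q\wedge t\leq p\wedge t'$.
\item For each $k$, both $\{p\wedge t:|t|=k\}$ and $\{p\wedge(t\conc\infty):|t|\geq k\}$ are predense below $p$.
\item For each $\alpha<\Lambda$, the conditions with $\alpha$ in their domain are dense.
\end{enumerate}
\end{Facts}

\begin{proof}
The maps $y\mapsto\theta_\alpha(t_\alpha\cup(|t|+y))-|t'|$ witness (1). For (2), given $q\leq p$, apply (1) and \eqref{eq:full} to the stem of $q$ that consists of $k+1$ entries $\infty$. For (3), use Lemma~\ref{lem:blocks} with the identity maps on $\dom(p)$, and give the new row any coding.
\end{proof}

We define the generic real $\dot x_\alpha$ as the set of all $m$ such that, for some $p$ in the generic filter, $m$ belongs to every set in the range of $\phi^p_\alpha$. These ranges shrink when $p$ is strengthened. So if all sets in the range of $\phi^p_\alpha$ have the same trace on $J\subseteq\omega$, then $p$ forces $\dot x_\alpha\cap J$ to be this trace. By continuity, for every pattern $z$ of $p$, every $\alpha\in\dom(p)$ and every $m$,
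\begin{equation}\label{eq:generic}
 p\wedge(z\rest n)\forc\dot x_\alpha\cap m=\phi^p_\alpha(z_\alpha)\cap m
 \quad\text{for all large }n.
\end{equation}

\begin{Lem}\label{lem:distinct}
The reals $\dot x_\alpha$ are forced to be infinite and pairwise different.
\end{Lem}

\begin{proof}
Let $\alpha<\beta$ be in $\dom(p)$. The pattern with constant value $\infty$ and \eqref{eq:generic} give extensions of $p$ that put arbitrarily large numbers into $\dot x_\alpha$ and $\dot x_\beta$. Next, let $z$ have the value $\infty$ until $\beta$ is released, and the value $\beta$ afterwards. Then $\phi^p_\alpha(z_\alpha)$ is infinite and $\phi^p_\beta(z_\beta)$ is finite. By \eqref{eq:generic}, some extension of $p$ forces $\dot x_\alpha\neq\dot x_\beta$.
\end{proof}

\begin{Lem}\label{lem:cc}
Two conditions that have the same codings on their common domain are compatible. Under CH, $P$ is $\aleph_2$-cc.
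\end{Lem}

\begin{proof}
Lemma~\ref{lem:blocks} gives a frame on the union of the two domains for which the identity maps are substitutions into both frames. This frame, with all the given codings, is a common extension. Under CH, any $\aleph_2$ conditions include $\aleph_2$ whose domains form a $\Delta$-system and whose codings agree on the root, since there are only $2^{\aleph_0}$ codings.
\end{proof}

\section{fusion, properness of $P$}\label{sec:fusion}

We write $q\leq_kp$ if
\begin{itemize}
\item $q\leq p$ has a witness $\theta$ with $m_n=c_n=n$ for all $n\leq k$, and
\item $L^q_n=L^p_n$ for $n\leq k$, and $L^q_{k+1}\supseteq L^p_{k+1}$.
\end{itemize}
The relation $\leq_k$ is transitive and follows from $\leq_{k+1}$. By (S2), such a witness satisfies $\theta_\alpha(y)\cap(k+1)=y\cap(k+1)$. Moreover, $p$ and $q$ have the same stems of length $k+1$. So Fact~\ref{facts}(1) gives
\begin{equation}\label{eq:keep}
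 q\leq_kp\ \text{ and }\ |t|=k+1\quad\text{imply}\quad q\wedge t\leq p\wedge t.
\end{equation}

\begin{Lem}[Fusion]\label{lem:fusion}
Suppose that $p_{k+1}\leq_kp_k$ for all $k$ and that $\bigcup_kL^{p_k}_k=\bigcup_k\dom(p_k)$. Then there is a $q$ with $q\leq_kp_k$ for all $k$.
\end{Lem}

\begin{proof}
Set $L^q_n=L^{p_n}_n$. This equals $L^{p_l}_n$ for all $l\geq n$. Let $\theta^k$ witness $p_{k+1}\leq_kp_k$, and set $\theta^{k,l}=\theta^k\circ\dots\circ\theta^{l-1}$ for $l>k$.

If $l\geq n$, then passing from $\theta^{k,l}$ to $\theta^{k,l+1}$ changes neither the parameters $m_n,c_n$ nor the part of any $\theta^{k,l}_\alpha(y)$ below $m_n$. So for $\alpha\in\dom(p_k)$ the maps $\theta^{k,l}_\alpha$ converge to maps $\theta^{k,\omega}_\alpha$, which satisfy (S1) and (S2) with the limit parameters.

To check (S3), let $z$ be an $L^q$-pattern. Then $z\rest l$ is a stem of $p_l$. Its image under $\theta^{k,l}$ is a stem of $p_k$ whose rows agree with the sets $\theta^{k,\omega}_\alpha(z_\alpha)$ below $m_l$. The union of these stems is the required pattern.

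By continuity, $\theta^{k,\omega}_\alpha=\theta^k_\alpha\circ\theta^{k+1,\omega}_\alpha$. Hence $\phi^q_\alpha:=\phi^{p_k}_\alpha\circ\theta^{k,\omega}_\alpha$ is the same for all $k$ with $\alpha\in\dom(p_k)$. Then $\theta^{k,\omega}$ witnesses $q\leq_kp_k$.
\end{proof}

The next lemma says that a dense set can be met at time $k$, provided that all rows move at that time.

\begin{Lem}\label{lem:decide}
Let $p\in P$, let $k\in\omega$, let $F\subseteq\dom(p)$ be finite, and let $D\subseteq P$ be open dense. Then there is a $q\leq_kp$ such that $F\subseteq L^q_{k+1}$ and $q\wedge(t\conc\infty)\in D$ for all stems $t$ of length $k$.
\end{Lem}

\begin{proof}
There are finitely many such stems, so by \eqref{eq:keep} it suffices to deal with a single $t$. Pick $r\leq p\wedge(t\conc\infty)$ in $D$. Replacing $r$ by $r\wedge(\infty,\dots,\infty)$, we may assume that $L^p_{k+1}\cup F\subseteq L^r_0$. Composing witnesses, we get a witness $\theta$ for $r\leq p$, with parameters $m_n,c_n$, such that $m_0>k$ and
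\[
 \theta_\alpha(y)\cap(k+1)=t_\alpha\cup\{k\}\quad\text{for all }\alpha\in\dom(p)\text{ and all }y.
\]

\textbf{The construction of $q$:}
We transplant $r$ above every stem of length $k+1$. A row that rests at time $k$ joins in later, at one of the times $c_n$.

The frame of $q$ is $(L^p_0,\dots,L^p_k,L^r_0,L^r_1,\dots)$. Set $M_n=C_n=n$ for $n\leq k$, and set $M_{k+1+n}=m_n$ and $C_{k+1+n}=c_n$. Let $\tau(y)=C_{\min(y\setminus k)}$, with $\tau(y)=\omega$ if $y\subseteq k$. For $\alpha\in\dom(p)$ define
\[
 \Theta_\alpha(y)=(y\cap k)\cup\bigl(\theta_\alpha(y-(k+1))\setminus\tau(y)\bigr),
 \qquad \phi^q_\alpha=\phi^p_\alpha\circ\Theta_\alpha .
\]
For $\beta\in\dom(r)\setminus\dom(p)$ set $\phi^q_\beta(y)=\phi^r_\beta(y-(k+1))$.

Then $q\wedge(t\conc\infty)=r$. The maps $\Theta_\alpha$ satisfy (S1) and (S2) with the parameters $M_n,C_n$. So $q\leq_kp$ will follow once we have checked (S3).

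\textbf{$\Theta$ maps patterns to patterns:}
Let $z$ be a pattern of $q$. Everything released by $z\rest(k+1)$ belongs to $L^r_0$, so $z'=(z(k+1+n))_{n\in\omega}$ is a pattern of $r$. Let $u=\theta(z')$, a pattern of $p$. For $j\geq k$ set
\[
 \lambda(j)=\max\{z(i):i\geq k,\ C_i\leq j\}.
\]
This is $0$ or a record of $z$ from $k$ on. By \eqref{eq:rec}, $\lambda(j)\in K_{L^q}(z\rest k)=K_{L^p}(z\rest k)$. Also, $\alpha<\lambda(j)$ if and only if $\tau(z_\alpha)\leq j$. Hence the sequence
\[
 u^*(j)=\begin{cases}z(j)&\text{if }j<k,\\ \min(u(j),\lambda(j))&\text{if }j\geq k\end{cases}
\]
has the rows $u^*_\alpha=\Theta_\alpha(z_\alpha)$ for $\alpha\in\dom(p)$.

We have to show that $u^*(j)\in K_{L^p}(u^*\rest j)$. This is clear if $j<k$ or $u^*(j)=\lambda(j)$. So let $u^*(j)=u(j)=\eta<\lambda(j)$, and set $j_0=\tau(z_\eta)\leq j$. By (S2) for $\Theta$ we have $u^*(j_0)>\eta$, so $j_0<j$. If $\eta\in L^p_{j_0+1}$, then $u^*(j_0)$ releases $\eta$. Otherwise, since $u$ is a pattern, $\eta$ is released by some $u(i)$ with $j_0<i<j$. As $\lambda(i)>\eta$, the entry $u^*(i)$ releases $\eta$ as well.
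\end{proof}

\begin{Thm}\label{thm:proper}
$P$ is proper. Moreover, for every $p\in P$ and every sequence $(D_k)_{k\in\omega}$ of open dense sets there is a $q\leq p$ such that $q\wedge(t\conc\infty)\in D_{|t|}$ for all stems $t$ of $q$.
\end{Thm}

\begin{proof}
Let $N\prec H(\chi)$ be countable, with $P$, $p$ and each $D_k$ in $N$. Enumerate the open dense sets of $N$, and intersect $D_k$ with the first $k$ of them. Also enumerate $N\cap\Lambda$.

Set $p_0=p$. Given $p_k\in N$, let $F$ consist of those among the first $k$ elements of $N\cap\Lambda$ that lie in $\dom(p_k)$. Apply Lemma~\ref{lem:decide} in $N$ to $F$ and $D_k$, and call the result $p_{k+1}$. All domains are subsets of $N$, so Lemma~\ref{lem:fusion} applies and gives a condition $q$. If $|t|=k$, then by \eqref{eq:keep}
\[
 q\wedge(t\conc\infty)\leq p_{k+1}\wedge(t\conc\infty)\in D_k\cap N .
\]
This proves the second claim. By Fact~\ref{facts}(2), it also shows that $q$ is $N$-generic.
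\end{proof}

\section{records and staircases, rapid reading}\label{sec:records}

So far, a name is read only at those times at which all rows move, and one may have to wait arbitrarily long for such a time. We now remove this dependence on the future.

The first step is a Ramsey theorem. Its proof is an instance of the Galvin--Glazer method, with a coherent family of idempotents as in \cite{Go92,So19}.

\begin{Lem}\label{lem:ramsey}
Let $L$ be a frame, and let $f_0,f_1,\dots$ be functions on the set of $L$-words, each with finite range. Then there is a substitution $\theta:L\to L$ such that, whenever $i\leq n$, the value $f_i(\theta(z))$ at a word $z$ depends only on $z\rest n$ and $\rec_n(z)$.
\end{Lem}

\begin{proof}
Let $a=\dom(L)$. The letters $\xi,\eta$ range over $a\cup\{\infty\}$. Let $\Sigma$ be the set of all eventually zero functions $\omega\to a\cup\{\infty\}$, and extend each $f_i$ to $\Sigma$, keeping its range finite. Under the pointwise maximum $\vee$, the set $\Sigma$ is a semigroup. The truncations $v|\xi=\min(v,\xi)$ are homomorphisms.

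We use the following standard facts \cite{HS12}. The space $\beta\Sigma$ of all ultrafilters on $\Sigma$, including the principal ones, is a semigroup under the product
\[
 C\in WW'\quad\text{iff}\quad\{v:\{v':v\vee v'\in C\}\in W'\}\in W .
\]
The map $W\mapsto WW'$ is continuous. The truncations extend to continuous homomorphisms $W\mapsto W|\xi$. Every nonempty closed subsemigroup of $\beta\Sigma$ contains an idempotent.

\textbf{The semigroups $\Gamma_\xi$:}
Call a nonzero $v\in\Sigma$ \emph{free} if each of its entries other than $0$ and $\infty$ is released by an earlier entry of $v$. The first nonzero entry of a free sequence is $\infty$. Let $S_n$ be the set of free sequences that vanish below $n$, and set
\[
 \Gamma_\xi=\bigl\{W\in\beta\Sigma:\{v|\xi:v\in S_n\}\in W\text{ for all }n\bigr\}.
\]
These sets are closed and nonempty. For $\eta\leq\xi$, truncation at $\eta$ maps $\Gamma_\xi$ onto $\Gamma_\eta$, by compactness.

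We also have $\Gamma_\xi\Gamma_\eta\subseteq\Gamma_\xi$ for $\eta\leq\xi$. Indeed, let $n$ be so large that $\eta\in L_n\cup\{\infty\}$, let $v\in S_n$, and let $v'$ be free and start after the last nonzero entry of $v$. Then $v\vee(v'|\eta)\in S_n$, and $(v|\xi)\vee(v'|\eta)$ is its truncation at $\xi$.

\textbf{Coherent idempotents:}
By recursion on $\xi$ we choose $W_\xi\in\Gamma_\xi$ such that
\begin{equation}\label{eq:absorb}
 W_\xi|\eta=W_\eta\quad\text{and}\quad W_\xi W_\eta=W_\xi\qquad\text{for all }\eta\leq\xi .
\end{equation}
Let $W_0$ be the principal ultrafilter at the zero sequence. For $\eta<\xi$ consider
\[
 E_\eta=\{W\in\Gamma_\xi: W|\eta=W_\eta\text{ and }WW_\eta=W\}.
\]
This is a closed subsemigroup. It is nonempty: if $W\in\Gamma_\xi$ and $W|\eta=W_\eta$, then $WW_\eta\in E_\eta$. By \eqref{eq:absorb} below $\xi$, the sets $E_\eta$ decrease as $\eta$ increases. Let $W_\xi$ be an idempotent in their intersection.

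\textbf{The blocks:}
For a finite set $R=\{\eta_1<\dots<\eta_k\}$ of nonzero values and $w\in\Sigma$, let $f_i^R(w)$ be the limit of $f_i(w\vee v)$ as $v$ runs along $W_{\eta_1}\cdots W_{\eta_k}$. Set $f_i^\emptyset=f_i$. For $\xi>0$ set $\xi*R=\{\xi\}\cup\{\eta\in R:\eta>\xi\}$. By \eqref{eq:absorb}, for any fixed $i,w,R,\xi$, the equation
\begin{equation}\label{eq:step}
 f_i^R\bigl(w\vee(v|\xi)\bigr)=f_i^{\xi*R}(w)
\end{equation}
holds for $W_\infty$-almost all $v$.

Set $m_0=0$. Given $m_n$ and $v_0,\dots,v_{n-1}$, choose $v_n\in S_{m_n}$ that satisfies \eqref{eq:step} in the following finitely many cases:
\begin{itemize}
\item $i\leq n$;
\item $w=\bigvee_{j<n}v_j|t(j)$ for a stem $t$ of length $n$;
\item $\xi$ and the elements of $R$ are nonzero members of $L_{n+1}\cup\{\infty\}$.
\end{itemize}
Let $c_n$ be the position of the first nonzero entry of $v_n$, and let $m_{n+1}$ lie beyond the last one. Lemma~\ref{lem:blocks} gives a substitution $\theta:L\to L$ with $\theta(z)=\bigvee_nv_n|z(n)$.

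Let $z$ be a word, and set $w_n=\bigvee_{j<n}v_j|z(j)$. We claim that for $n\geq i$,
\[
 f_i^{\rec_{n+1}(z)}(w_{n+1})=f_i^{\rec_n(z)}(w_n).
\]
This is trivial if $z(n)=0$. Otherwise $\rec_n(z)=z(n)*\rec_{n+1}(z)$, and $\rec_{n+1}(z)\subseteq L_{n+1}\cup\{\infty\}$ by \eqref{eq:rec}. So the claim is an instance of \eqref{eq:step}. For large $n$, both sides equal $f_i(\theta(z))$. Hence $f_i(\theta(z))=f_i^{\rec_n(z)}(w_n)$ for all $n\geq i$.
\end{proof}

The second step makes the records depend on the past only. Before each entry we insert a staircase that climbs through all smaller available values. Which values are available depends on the past of many rows, but each row can compute its own share of the staircase from its own past.

\begin{Lem}\label{lem:stairs}
For every frame $L$ there are a frame $L'$ with the same domain and a substitution $\sigma:L'\to L$, with parameters $m_n,c_n$, such that the following holds. If $z$ is an $L'$-pattern and $z(j)=\infty$ for some $j\geq n$, then
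\[
 \rec_{m_n}(\sigma(z))=K_{L'}(z\rest n)\setminus\{0\}.
\]
\end{Lem}

\begin{proof}
Set $m_0=0$, $L'_n=L_{m_n}$, $c_n=m_n+|L'_n|$ and $m_{n+1}=c_n+1$. Enumerate $L'_n\cup\{\infty\}$ in increasing order as $(\eta_j)_{m_n\leq j\leq c_n}$.

For finite $h\subseteq\omega$ let $l(h)=\max(h)+1$, with $l(\emptyset)=0$. Let $\rho_\alpha(h)$ be the least element of $L'_{l(h)}\cup\{\infty\}$ above $\alpha$. Define
\[
 \sigma_\alpha(y)=\bigcup_{n\in y}\{j\in[m_n,m_{n+1}):\eta_j\geq\rho_\alpha(y\cap n)\}.
\]
These maps satisfy (S1) and (S2).

Fix an $L'$-pattern $z$, and write $K_n=K_{L'}(z\rest n)$. We claim:
\begin{equation}\label{eq:own}
 \rho_\alpha(z_\alpha\cap n)\text{ is the least element of $K_n$ above $\alpha$.}
\end{equation}
Let $l=l(z_\alpha\cap n)$ and $\rho=\rho_\alpha(z_\alpha\cap n)$. An element of $K_n$ above $\alpha$ lies in $L'_0\cup\{\infty\}$, or it is released at a time when row $\alpha$ moves. In both cases it lies in $L'_l\cup\{\infty\}$, and so it is at least $\rho$. It remains to see that $\rho\in K_n$. This is clear if $l=0$. Otherwise $z(l-1)$ is an element of $K_n$ above $\alpha$, so $\rho\leq z(l-1)$. Then $\rho$ either equals $z(l-1)$ or is released by it. This proves \eqref{eq:own}.

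By \eqref{eq:own}, the sets $\sigma_\alpha(z_\alpha)$ are the rows of the sequence $u$ given by
\[
 u(j)=\min\bigl(z(n),\ \max\{\eta\in K_n:\eta\leq\eta_j\}\bigr)\qquad(m_n\leq j\leq c_n).
\]
On $[m_n,c_n]$ this sequence is nondecreasing, takes exactly the values $\eta\in K_n$ with $\eta\leq z(n)$, and ends with $z(n)$. So on this interval it releases exactly those elements of $L_{c_n+1}=L'_{n+1}$ that are below $z(n)$. By induction, $u\rest m_n$ is an $L$-stem and $K_L(u\rest m_n)=K_n$. This proves (S3).

By \eqref{eq:rec}, $\rec_{m_n}(u)\subseteq K_n\setminus\{0\}$. Conversely, let $0<\eta\in K_n$, and let $n'\geq n$ be least with $z(n')\geq\eta$. All entries of $u$ in $[m_n,m_{n'})$ are below $\eta$. Since $\eta\in K_{n'}$, the staircase on $[m_{n'},c_{n'}]$ passes through $\eta$. So $\eta$ is a record.
\end{proof}

Let $\dot X$ be a name for a subset of $\omega$. We say that $q$ \emph{reads $\dot X$ rapidly} if $q\wedge t$ decides $\dot X\cap|t|$ for every stem $t$ of $q$.

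\begin{Thm}\label{thm:rapid}
For every $p$ and $\dot X$, some $q\leq p$ reads $\dot X$ rapidly.
\end{Thm}

\begin{proof}
By Theorem~\ref{thm:proper} we may assume that $p\wedge(t\conc\infty)$ decides $\dot X\cap|t|$ for all stems $t$. Let $w$ be a word of $p$. If $w(k)=\infty$ for some $k\geq i$, let $f_i(w)$ be the value of $\dot X\cap i$ decided by $p\wedge(w\rest(k+1))$; this value does not depend on $k$. Otherwise set $f_i(w)=\emptyset$.

Take $\theta$ from Lemma~\ref{lem:ramsey} for these functions, and $\sigma$ from Lemma~\ref{lem:stairs} for the frame $L^p$. Let $m_n$ be the parameters of $\sigma$, and set $q=p\circ(\theta\circ\sigma)$.

Fix a stem $t$ of $q$ of length $n$. Let $t'$ be any longer stem that extends $t$ and ends with $\infty$, and let $z$ be $t'$ followed by zeros. By \eqref{eq:full}, the stem $\theta(\sigma(t'))$ has an entry $\infty$ at a position $\geq n$. So by Fact~\ref{facts}(1),
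\[
 q\wedge t'\forc\dot X\cap n=f_n(\theta(\sigma(z))).
\]
As $n\leq m_n$, this value depends only on $\sigma(z)\rest m_n$ and $\rec_{m_n}(\sigma(z))$. Both are determined by $t$. The conditions $q\wedge t'$ are predense below $q\wedge t$, so $q\wedge t$ decides $\dot X\cap n$.
\end{proof}

We close this section with some informal comments on the definition of $P$. Nothing later depends on them.
\begin{itemize}
\item In the ordinary product of two Miller forcings, consider the set of all $n$ after which the first generic reaches its next element earlier than the second. It splits every old infinite set. Nesting the moves is meant to prevent this.
\item With infinitely many rows, nesting is not enough. If every value were available at all times, a name could report the largest entry since the last $\infty$. Releasing values gradually allows us to choose each block after the finitely many values that can follow it.
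\item A name can also report the largest entry before the next $\infty$. Staircases hide this information, but they may use only released values. This is why substitutions must be allowed to depend on the past.
\item For Lemma~\ref{lem:cc}, on the other hand, no row should depend on another one. Statement \eqref{eq:own} reconciles these two demands.
\end{itemize}

\section{$P$ preserves P-points}\label{sec:ppoints}

An ultrafilter $U$ is a P-point if for every sequence $(A_n)$ in $U$ there is an $A\in U$ such that each $A\setminus A_n$ is finite.

\begin{Thm}\label{thm:ppoint}
If $U$ is a P-point, then $P$ forces that $U$ generates an ultrafilter.
\end{Thm}

By properness, the generated ultrafilter is then again a P-point.

\begin{proof}
Given $p$ and $\dot X$, we find an extension of $p$ and a set in $U$ that is forced to be contained in $\dot X$ or disjoint from $\dot X$.

Let $q\leq p$ read $\dot X$ rapidly. For a word $z$ of $q$, let $X^q_z\subseteq\omega$ be the set such that
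\[
 q\wedge(z\rest n)\forc\dot X\cap n=X^q_z\cap n\quad\text{for all }n .
\]
If $\theta$ witnesses $r\leq q$, then by Fact~\ref{facts}(1) the condition $r$ also reads $\dot X$ rapidly, and $X^r_z=X^q_{\theta(z)}$.

\emph{Step 1:} Color each word $z$ of $q$ according to whether $X^q_z\in U$. Apply Lemma~\ref{lem:ramsey} with each $f_i$ equal to this coloring, and let $\theta$ be the result. All words $z$ with $z(0)=\infty$ have $\rec_0(z)=\{\infty\}$, so their images under $\theta$ have the same color. Set $r=(q\circ\theta)\wedge(\infty)$. Replacing $\dot X$ by its complement if necessary, we get $X^r_z\in U$ for all words $z$ of $r$.

\emph{Step 2:} There are only countably many words. So we can pick $A\in U$ and numbers $g(n)>n$ such that $A\setminus g(n)\subseteq X^r_z$ for each of the finitely many words $z$ that vanish from $n$ on. Set $n_0=0$ and $n_{i+1}=g(n_i+1)$. For some $e\in\{0,1\}$, the set
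\[
 B=A\cap\bigcup\{[n_i,n_{i+1}):i\geq1,\ i\not\equiv e\bmod 2\}
\]
belongs to $U$. Let $\sigma:L^r\to L^r$ be the thinning to $C=\{n_i:i\equiv e\bmod 2\}$, and set $r'=r\circ\sigma$. We show that $r'\forc B\subseteq\dot X$.

Let $m\in B$, say $m\in[n_i,n_{i+1})$. Let $t$ be a stem of $r'$ of length $n_{i+1}$, and set $t'=\sigma(t)\rest n_{i+1}$. The nonzero entries of $t'$ lie at positions in $C\cap n_{i+1}$, so $t'$ vanishes from $n_{i-1}+1$ on. Let $z$ be $t'$ followed by zeros. Since $m\in A$ and $m\geq n_i=g(n_{i-1}+1)$, we have $m\in X^r_z$. Since $m<|t'|$, the condition $r\wedge t'$ forces $m\in\dot X$. So does the stronger condition $r'\wedge t$. By Fact~\ref{facts}(2), $r'\forc m\in\dot X$.
\end{proof}

\section{Any two ultrafilters are nearly coherent}\label{sec:ncf}

From now on we assume CH, fix $\delta$ and $\mu$ as in Theorem~\ref{thm:main}, and let $\Lambda$ be the ordinal sum $\mu+\delta$. So $|\Lambda|=\mu$ and $\cf(\Lambda)=\delta\geq\aleph_2$. By Lemma~\ref{lem:cc} and Theorem~\ref{thm:proper}, $P$ preserves cardinals and cofinalities.

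Let $G$ be $P$-generic over $V$, and let $x_\alpha$ be the value of $\dot x_\alpha$. By Lemma~\ref{lem:distinct}, the function
\[
 \pi_\alpha(m)=|x_\alpha\cap m|
\]
is finite-to-one. For $A\subseteq\omega$ set $A^\alpha=\pi_\alpha^{-1}[\pi_\alpha[A]]$.

\begin{Lem}\label{lem:apart}
Let $A\in V$ be an infinite subset of $\omega$, and let $Y\in V[G]$ be unbounded in $\Lambda$. Then there are $\alpha,\beta\in Y$ such that $A^\alpha\cup A^\beta$ is cofinite.
\end{Lem}

\begin{proof}
Let $p$ force that $\dot Y$ is unbounded. We look for an extension of $p$ that forces the conclusion.

By recursion on $i<\omega_2$, choose $p'_i\leq p$ and $\alpha'_i\in\dom(p'_i)$ such that $p'_i\forc\alpha'_i\in\dot Y$ and $\alpha'_i$ lies above $\dom(p'_j)$ for all $j<i$. By CH, there are three of these conditions whose domains form a $\Delta$-system with some root $u$ and whose codings agree on $u$. Call the last two $p_0$ and $p_1$, and call their chosen rows $\alpha_0$ and $\alpha_1$. The root is contained in the domain of the first of the three, so $\alpha_0$ and $\alpha_1$ lie above $u$.

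For $e\in\{0,1\}$, let $\zeta_e$ be the least element of $\dom(p_e)$ above $u$, and let $\phi_e$ be the coding of $p_e$ at $\alpha_e$. So $\zeta_e\leq\alpha_e$. Pick $N$ such that $\zeta_e\in L^{p_e}_{N+1}$ for both $e$.

\emph{Step 1:} Set $j_{-1}=N$. Choose in turn $k_0,j_0,k_1,j_1,\dots$, with $k_n\in A$ and both sequences strictly increasing, such that for both $e$:
\begin{itemize}
\item $\phi_e(y)\subseteq k_n$ for all $y\subseteq j_{n-1}+1$, and
\item $\phi_e(y)\cap(k_n+1)$ depends only on $y\cap j_n$.
\end{itemize}
This is possible because codings are continuous and map finite sets to finite sets.

Suppose that $y\subseteq\{N\}\cup\{j_i:i\geq0,\ i\equiv e\bmod2\}$ and $n\not\equiv e\bmod2$. Then $y\cap j_{n+1}\subseteq j_{n-1}+1$. So $\phi_e(y)\cap(k_{n+1}+1)\subseteq k_n$, that is,
\begin{equation}\label{eq:gap}
 \phi_e(y)\cap[k_n,k_{n+1}]=\emptyset .
\end{equation}

\emph{Step 2:} We apply Lemma~\ref{lem:blocks} to both frames $L^{p_e}$, with $m_n=j_{2n}$. The stem $s$ has the entry $\infty$ at $N$, so it releases $\zeta_e$. The $n$-th block for $p_e$ has the entry $\infty$ at $j_{2n+e}$ and the entry $\zeta_e$ at $j_{2n+1-e}$. All other entries are $0$. We get a single frame $L'$ with domain $\dom(p_0)\cup\dom(p_1)$, and substitutions $\theta^e:L'\to L^{p_e}$ with
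\begin{align*}
 \theta^e_\gamma(y)&=\{N\}\cup\{j_{2n},j_{2n+1}:n\in y\}\quad\text{for }\gamma\in u,\\
 \theta^e_{\alpha_e}(y)&=\{N\}\cup\{j_{2n+e}:n\in y\}.
\end{align*}
The two substitutions agree on $u$. So the frame $L'$ and the codings $\phi^{p_e}_\gamma\circ\theta^e_\gamma$ form a condition $q\leq p_0,p_1$.

By \eqref{eq:gap}, $q$ forces that each interval $[k_n,k_{n+1}]$ is disjoint from $\dot x_{\alpha_0}$ or from $\dot x_{\alpha_1}$. If it is disjoint from $\dot x_{\alpha_e}$, then $\pi_{\alpha_e}$ is constant on it. Since $k_n\in A$, the interval is then contained in $A^{\alpha_e}$. So $q$ forces that $A^{\alpha_0}\cup A^{\alpha_1}$ contains all numbers $\geq k_0$.
\end{proof}

By CH there is a P-point $U$ in $V$, and $|U|=\aleph_1$. By Theorem~\ref{thm:ppoint}, it generates an ultrafilter $U^*$ in $V[G]$. In particular, $\mathfrak u=\aleph_1$ in $V[G]$.

\begin{Lem}\label{lem:ncf}
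In $V[G]$, every ultrafilter $U'$ satisfies $\pi_\alpha(U')=\pi_\alpha(U^*)$ for all sufficiently large $\alpha<\Lambda$.
\end{Lem}

\begin{proof}
For $A\in U$ let $Y_A=\{\alpha<\Lambda:A^\alpha\notin U'\}$. The union of two sets outside $U'$ is not cofinite, so $Y_A$ is bounded by Lemma~\ref{lem:apart}. Since $|U|<\cf(\Lambda)$, the union of all the $Y_A$ is bounded as well. For $\alpha$ above this union, $\pi_\alpha(U')$ contains $\pi_\alpha[A]$ for every $A\in U$. These sets generate the ultrafilter $\pi_\alpha(U^*)$.
\end{proof}

So NCF holds in $V[G]$. Restricting $(\pi_\alpha)_{\alpha<\Lambda}$ to a cofinal set of order type $\delta$ proves Theorem~\ref{thm:uniform}.

\section{The dominating number and the continuum}\label{sec:values}

Let $\dot g$ be a name for an element of $\omega^\omega$. We say that $p$ \emph{reads} $\dot g$ if $p\wedge(t\conc\infty)$ decides $\dot g\rest(|t|+1)$ for every stem $t$. By Theorem~\ref{thm:proper}, the conditions that read $\dot g$ are dense.

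\begin{Lem}
$P$ forces $\mathfrak d\leq\delta$.
\end{Lem}

\begin{proof}
Fix a cofinal set $C\subseteq\Lambda$ of size $\delta$. We show that the functions
\[
 n\mapsto f(\min(x_\alpha\setminus n))\qquad(f\in\omega^\omega\cap V,\ \alpha\in C)
\]
form a dominating family. By CH there are at most $\delta$ of them.

Let $p$ read $\dot g$. Let $f(k)$ bound all values of $\dot g\rest(k+1)$ decided by the finitely many conditions $p\wedge(t\conc\infty)$ with $|t|=k$. Pick $\alpha\in C$ above $\dom(p)$. As in Fact~\ref{facts}(3), extend $p$ to $q$ by adding the row $\alpha$, with the identity as its coding.

Suppose that $q\in G$ and $k\in x_\alpha$. There is a stem $t'$ of length $k+1$ with $q\wedge t'\in G$, and necessarily $t'(k)>\alpha$. By \eqref{eq:full} and Fact~\ref{facts}(1), $G$ contains some $p\wedge(t\conc\infty)$ with $|t|=k$. Hence $g(n)\leq f(k)$ for all $n\leq k$.
\end{proof}

\begin{Lem}
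$P$ forces $\mathfrak d\geq\delta$.
\end{Lem}

\begin{proof}
Since $\cf(\Lambda)=\delta$, it suffices to show the following for each name $\dot g$: for all sufficiently large $\alpha$, it is forced that $\min(\dot x_\alpha\setminus n)>\dot g(n)$ for infinitely many $n$.

Take a maximal antichain of conditions that read $\dot g$. It has size at most $\aleph_1$, so all large $\alpha$ lie above the domains of all its members. Fix such an $\alpha$. Let $p$ be in the antichain, and let $\theta$ witness $q\leq p$, where $\alpha\in\dom(q)$.

Let $z$ be the pattern of $q$ that has the value $\infty$ until $\alpha$ is released, and the value $\alpha$ afterwards. Then $z_\alpha$ is finite, so $\phi^q_\alpha(z_\alpha)\subseteq n$ for all large $n$. Fix such an $n$. By \eqref{eq:full}, the pattern $\theta(z)$ has infinitely many entries $\infty$. So some $q\wedge(z\rest l)$ decides $\dot g(n)$, say as $m$. By \eqref{eq:generic}, for larger $l$ this condition also forces that $\dot x_\alpha$ has no element in $[n,m]$. As $q$ was arbitrary and $n$ can be arbitrarily large, the claim follows.
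\end{proof}

\begin{Lem}
$P$ forces $\mathfrak c=\mu$.
\end{Lem}

\begin{proof}
Lemma~\ref{lem:distinct} gives $\mathfrak c\geq\mu$. By Theorem~\ref{thm:rapid}, every subset of $\omega$ in $V[G]$ has the form $\{m:G\cap B_m\neq\emptyset\}$ for a sequence $(B_m)_{m\in\omega}\in V$ of finite subsets of $P$. There are only $|P|^{\aleph_0}=\mu$ such sequences.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\begin{thebibliography}{99}

\bibitem{Bl86} A.~Blass, \emph{Near coherence of filters. I. Cofinal equivalence of models of arithmetic}, Notre Dame J. Formal Logic \textbf{27} (1986), 579--591.

\bibitem{Bl87} A.~Blass, \emph{Near coherence of filters. II. Applications to operator ideals, the Stone--\v Cech remainder of a half-line, order ideals of sequences, and slenderness of groups}, Trans. Amer. Math. Soc. \textbf{300} (1987), 557--581.

\bibitem{Bl89} A.~Blass, \emph{Applications of superperfect forcing and its relatives}, Set theory and its applications, Lecture Notes in Math. 1401, Springer, 1989, 18--40.

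\bibitem{Bl90} A.~Blass, \emph{Groupwise density and related cardinals}, Arch. Math. Logic \textbf{30} (1990), 1--11.

\bibitem{Bl10} A.~Blass, \emph{Combinatorial cardinal characteristics of the continuum}, Handbook of set theory, Springer, 2010, 395--489.

\bibitem{BS87} A.~Blass and S.~Shelah, \emph{There may be simple $P_{\aleph_1}$- and $P_{\aleph_2}$-points and the Rudin--Keisler ordering may be downward directed}, Ann. Pure Appl. Logic \textbf{33} (1987), 213--243.

\bibitem{BS89} A.~Blass and S.~Shelah, \emph{Near coherence of filters. III. A simplified consistency proof}, Notre Dame J. Formal Logic \textbf{30} (1989), 530--538.

\bibitem{BS89b} A.~Blass and S.~Shelah, \emph{Ultrafilters with small generating sets}, Israel J. Math. \textbf{65} (1989), 259--271.

\bibitem{CKM} M.~A. Cardona, L.~D. Klausner and D.~A. Mej\'ia, \emph{Continuum many different things: localisation, anti-localisation and Yorioka ideals}, arXiv:2110.11614.

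\bibitem{FGKS} A.~Fischer, M.~Goldstern, J.~Kellner and S.~Shelah, \emph{Creature forcing and five cardinal characteristics in Cicho\'n's diagram}, Arch. Math. Logic \textbf{56} (2017), 1045--1103.

\bibitem{Go92} W.~T. Gowers, \emph{Lipschitz functions on classical spaces}, European J. Combin. \textbf{13} (1992), 141--151.

\bibitem{HS12} N.~Hindman and D.~Strauss, \emph{Algebra in the Stone--\v Cech compactification}, 2nd ed., de Gruyter, 2012.

\bibitem{KS09} J.~Kellner and S.~Shelah, \emph{Decisive creatures and large continuum}, J. Symbolic Logic \textbf{74} (2009), 73--104.

\bibitem{KS12} J.~Kellner and S.~Shelah, \emph{Creature forcing and large continuum: the joy of halving}, Arch. Math. Logic \textbf{51} (2012), 49--70.

\bibitem{MS09} H.~Mildenberger and S.~Shelah, \emph{The near coherence of filters principle does not imply the filter dichotomy principle}, Trans. Amer. Math. Soc. \textbf{361} (2009), 2305--2317.

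\bibitem{MS11} H.~Mildenberger and S.~Shelah, \emph{The minimal cofinality of an ultrapower of $\omega$ and the cofinality of the symmetric group can be larger than $\mathfrak b^+$}, J. Symbolic Logic \textbf{76} (2011), 1322--1340.

\bibitem{Mi84} A.~W. Miller, \emph{Rational perfect set forcing}, Axiomatic set theory, Contemp. Math. 31, Amer. Math. Soc., 1984, 143--159.

\bibitem{Sh08} S.~Shelah, \emph{Groupwise density cannot be much bigger than the unbounded number}, Math. Log. Q. \textbf{54} (2008), 340--344.

\bibitem{So19} S.~Solecki, \emph{Monoid actions and ultrafilter methods in Ramsey theory}, Forum Math. Sigma \textbf{7} (2019), e2.

\end{thebibliography}

\end{document}
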